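\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\rkhs}{\mathcal{H}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Mult}{Mult}

\title[Carleson's theorem fails in several variables]{Carleson's interpolation theorem fails in several variables: strong separation, Carleson measures and conformal invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

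\begin{abstract}
A sequence is strongly separated if each of its points can be isolated from all the others by a holomorphic function, with a uniform bound. Carleson's theorem says that, in the unit disc, such sequences are interpolating for $H^\infty$. We show that this is false in the ball, in the polydisc and in every bounded domain with $C^2$ boundary in $\C^n$, $n\ge2$, even if the separation constants tend to $1$. In the ball and in the polydisc our sequences are moreover interpolating for $H^2$. The construction works in every conformally invariant algebra. As a corollary, for $n\geq 2$, strong separation and the Carleson measure condition imply interpolation by multipliers of $A^2_\alpha(\B_n)$ exactly when $\alpha\le1$.
\end{abstract}

\maketitle

\section{Introduction}

For $\alpha>0$, let $A^2_\alpha(\B_n)$ be the Hilbert space on the unit ball of $\C^n$ with reproducing kernel $(1-\langle z,w\rangle)^{-\alpha}$. It is a weighted Bergman space if $\alpha>n$, the Hardy space if $\alpha=n$ and the Drury--Arveson space if $\alpha=1$, while $\alpha<1$ is the Dirichlet range. For $n=1$ these are the Hilbert members of the conformally invariant scale $A^p_\alpha$ of Brevig, Kulikov, Seip and Zlotnikov \cite{BKSZ}. Dayan, Llinares and Monsalve-L\'opez \cite{DLM} recently proved that the Carleson measures of $A^p_\alpha$ in the Dirichlet range do not depend on $p$, and related them to conformal invariance. Carleson measures originate in the problem of interpolation by bounded functions. In this work we go back to that problem, and we determine how much of its solution survives along the conformally invariant scale.

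Let $\A$ be a Banach algebra of holomorphic functions on a bounded domain $\Omega\subset\C^n$, containing the polynomials. Point evaluations are characters, so $\|f\|_\infty\le\|f\|_\A$. A set $Z\subset\Omega$ is \emph{interpolating} for $\A$ if every bounded function $v$ on $Z$ is the restriction of some $f\in\A$. By the open mapping theorem one can then take $\|f\|_\A\le M\|v\|_\infty$. The infimum of such $M$ is the interpolation constant $M(Z)$. We also set
\[
\delta(z,Z):=\sup\{|f(z)|:\ \|f\|_\A\le1,\ f=0\text{ on }Z\setminus\{z\}\},\qquad
\delta(Z):=\inf_{z\in Z}\delta(z,Z),
\]
and we call $Z$ \emph{strongly separated} if $\delta(Z)>0$. (The terms \emph{uniformly separated} and \emph{dual bounded} are also in use.) Given a Hilbert space $\rkhs$ with kernels $k_z$, a sequence $(z_j)$ is \emph{Carleson} for $\rkhs$ if $f\mapsto(f(z_j)/\|k_{z_j}\|)_j$ maps $\rkhs$ into $\ell^2$. It is \emph{interpolating for $\rkhs$} if this map is also onto.

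Interpolating sequences for $\A$ are strongly separated. Carleson \cite{Car} proved that the converse holds for $H^\infty(\D)$. In that case $\delta(z,Z)=\prod_{w\in Z\setminus\{z\}}\rho(z,w)$, where $\rho(z,w)=|z-w|/|1-\overline wz|$, so his theorem has two natural extensions to several variables: one through the product and one through $\delta$. The first is understood. The corresponding product condition implies interpolation in the ball, by Berndtsson \cite{Ber}, and in the polydisc, by Berndtsson, Chang and Lin \cite{BCL}, but it is not necessary. The second is the one that would give a characterization.

\begin{question}\label{q:1}
Let $n\ge2$. Is every strongly separated sequence for $H^\infty(\B_n)$, or for $H^\infty(\D^n)$, interpolating?
\end{question}

Varopoulos \cite{Var} showed that interpolating sequences are Carleson for the Hardy space, so there is also a weaker version.

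\begin{question}\label{q:2}
Does the conclusion hold if the sequence is also assumed to be Carleson for $H^2$?
\end{question}

The problem goes back at least to Kronstadt \cite{Kro}, who obtained positive results in the polydisc under geometric restrictions. It is shown in \cite{BCL} that pairwise separation and the Carleson condition do not suffice in the bidisc. Agler and McCarthy \cite{AMc} characterized the interpolating sequences of the bidisc through the Gram matrices of all admissible kernels, leaving open whether strong separation is enough. In the ball, Amar \cite{Amar} proved that a strongly separated sequence for $H^\infty$ is interpolating for every $H^p$ with $1\le p<\infty$. To our knowledge, both questions have remained open in both domains. We answer them in the negative.

\begin{theorem}\label{theo:main}
Let $n\ge2$, and let $\Omega$ be $\B_n$, $\D^n$, or any bounded domain in $\C^n$ with $C^2$ boundary. There is a sequence $Z=(z_j)$, strongly separated for $H^\infty(\Omega)$ and with
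\[
\lim_{j\to\infty}\delta(z_j,Z)=1,
\]
which is not interpolating for $H^\infty(\Omega)$. In fact, $Z$ is not a finite union of interpolating sequences.
\end{theorem}

The construction uses very little about $H^\infty$. If $\Omega$ is $\B_n$ or $\D^n$, we call $\A$ \emph{conformally invariant} if $\|f\circ\varphi\|_\A\le C\|f\|_\A$ for all $f\in\A$ and all automorphisms $\varphi$ of $\Omega$. Passing to the equivalent norm $\sup_\varphi\|f\circ\varphi\|_\A$, we always assume that automorphisms act isometrically. The multiplier algebra of $A^2_\alpha(\B_n)$ is an example for every $\alpha>0$.

\begin{theorem}\label{theo:inv}
Let $n\ge2$, let $\Omega$ be $\B_n$ or $\D^n$, and let $\A$ be a conformally invariant algebra on $\Omega$. There is a sequence $Z=(z_j)$ such that:
\begin{enumerate}
\item $Z$ is strongly separated for $\A$, and $\delta(z_j,Z)\to1$ if $\A=H^\infty(\Omega)$;
\item the finite subsets of $Z$ have unbounded interpolation constants, so that $Z$ is not interpolating for $\A$;
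\item $Z$ is interpolating for $A^2_\beta(\B_n)$ for every $\beta>1$ if $\Omega=\B_n$, and for $H^2(\D^n)$ if $\Omega=\D^n$.
\end{enumerate}
\end{theorem}

The closest earlier results concern the range $\alpha\le1$, where $A^2_\alpha(\B_n)$ is a complete Pick space. There, Aleman, Hartz, McCarthy and Richter \cite{AHMR} proved that every Carleson sequence which is weakly separated (uniformly separated in pairs by multipliers) is interpolating for the multiplier algebra. Hence $\beta=1$ cannot be allowed in (3) when $\A=H^\infty(\B_n)$. Chalmoukis, Dayan and Hartz \cite{CDH} constructed strongly separated sequences that are not interpolating for multipliers in the weighted Dirichlet spaces $A^2_\alpha(\D)$, $0<\alpha<1$, and in the Drury--Arveson space. Their sequences fail the Carleson condition. Theorem \ref{theo:inv} settles all the remaining cases.

\begin{corollary}\label{coro:scale}
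Let $n\ge1$, $\alpha>0$ and $\A=\Mult(A^2_\alpha(\B_n))$.
\begin{enumerate}
\item Every strongly separated sequence is interpolating for $\A$ if and only if $n=1$ and $\alpha\ge1$.
\item Every strongly separated sequence which is Carleson for $A^2_\alpha(\B_n)$ is interpolating for $\A$ if and only if $n=1$ or $\alpha\le1$.
\end{enumerate}
\end{corollary}

The proof rests on two observations. First, if the points of a non-interpolating set can be isolated up to a small error, then those of a \emph{minimal} finite subset with large interpolation constant can be isolated exactly. Second, a Cantor family of analytic discs can look like a single disc at every scale and still be a uniqueness set. We place points next to such a family at all scales. A function vanishing on one disc almost isolates each point, but no function can vanish on all the discs, and the resulting errors add up over the scales.

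Section \ref{sec:almost} contains the first observation. In Section \ref{sec:conf} we build the configurations, for the ball and the polydisc at once, and in Section \ref{sec:cm} we estimate their Gram matrices. Section \ref{sec:seq} assembles finite sets into sequences and proves the results above.

\section{Almost separated sets}\label{sec:almost}

Since $\A$ contains the polynomials, $M(F)<\infty$ for every finite set $F$. We agree that $M(\emptyset)=0$.

\begin{lemma}\label{lemma:min}
Let $S\subset\Omega$ be a set whose finite subsets have unbounded interpolation constants for $\A$, and let $0<\eta<a^2$, $a>0$. Suppose that for each $P\in S$ there is $\psi_P\in\A$ with
\[
\|\psi_P\|_\A\le1,\qquad |\psi_P(P)|\ge a,\qquad |\psi_P|\le\eta\ \text{ on }S\setminus\{P\}.
\]
Then there is a finite set $F\subset S$ such that
\[
M(F)>\frac1{\sqrt\eta}\qquad\text{and}\qquad\delta(F)\ge\frac{a-\sqrt\eta}{1+\sqrt\eta}.
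\]
\end{lemma}

\begin{proof}
Among the finite sets $F\subset S$ with $M(F)>\eta^{-1/2}$, choose one of least cardinality. Let $P\in F$ and $\gamma>\sqrt\eta$. By minimality $M(F\setminus\{P\})\le\eta^{-1/2}$, so there is $g\in\A$ with $\|g\|_\A\le\gamma$ and $g=\psi_P$ on $F\setminus\{P\}$. The function $\psi_P-g$ vanishes on $F\setminus\{P\}$, has norm at most $1+\gamma$, and has modulus at least $a-\gamma$ at $P$. Now let $\gamma\to\sqrt\eta$.
\end{proof}

The next lemma is a standard averaging argument of Drury, Bernard and Varopoulos; see \cite[Ch.~VII]{Gar}.

\begin{lemma}\label{lemma:avg}
Let $\A=H^\infty(\Omega)$, let $F$ be finite and let $M>M(F)$. There are holomorphic functions $f_P$, $P\in F$, with $f_P(P)=1$ and $\sum_{P\in F}|f_P|^2\le M^2$ on $\Omega$.
\end{lemma}

\begin{proof}
For $\varepsilon\in\{-1,1\}^F$ choose $g_\varepsilon$ with $\|g_\varepsilon\|_\infty\le M$ and $g_\varepsilon(P)=\varepsilon_P$. Let $f_P$ be the average of $\varepsilon_Pg_\varepsilon$ over all $\varepsilon$, and apply Bessel's inequality at each point of $\Omega$.
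\end{proof}

\begin{corollary}\label{coro:union}
If $Z$ is strongly separated for $H^\infty(\Omega)$ and is a finite union of interpolating sequences, then its finite subsets have bounded interpolation constants.
\end{corollary}

\begin{proof}
Let $F\subset Z$ be finite. Applying Lemma \ref{lemma:avg} to each piece of the union, we get $f_P$ with $f_P(P)=1$ and $\sum_{P\in F}|f_P|^2\le C$, where $C$ does not depend on $F$. Take $\phi_P$ equal to $1$ at $P$ and to $0$ on the rest of $Z$, with $\|\phi_P\|_\infty\le2/\delta(Z)$. Then $\sum_{P\in F}v(P)f_P^2\phi_P$ interpolates $v$ on $F$, and its norm is at most $2C\|v\|_\infty/\delta(Z)$.
\end{proof}

\section{A concrete class of configurations}\label{sec:conf}

In this section and the next, $n\ge2$, $\Omega$ is $\B_n$ or $\D^n$, and $\A$ is conformally invariant. Put $\kappa=2$ for the ball and $\kappa=1$ for the polydisc. Let $\HH$ be the upper half-plane and
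\[
U:=\{(z,w)\in\C^2:\ \im z>\kappa|\im w|^\kappa\}.
\]
For $R>0$, set $b_R(\zeta)=(\zeta-iR)/(\zeta+iR)$. If $\kappa=1$, then
\[
\Gamma_R(z,w):=\big(b_R(z+w),\,b_R(z-w)\big)
\]
maps $U$ biholomorphically onto $\D^2$. If $\kappa=2$, then $\zeta=z+iw^2$ satisfies $\im\zeta-|w|^2=\im z-2(\im w)^2$, so the Cayley transform
\[
\Gamma_R(z,w):=\left(\frac{\zeta-iR^2}{\zeta+iR^2},\,\frac{2iRw}{\zeta+iR^2}\right)
\]
maps $U$ biholomorphically onto $\B_2$. We identify $U$ with the slice $\Omega\cap(\C^2\times\{0\})$ by means of $\Gamma_1$.

Every automorphism of the slice extends to an automorphism of $\Omega$ (for the ball, see \cite[\S2.2]{Rud}). This applies to $\Gamma_R\circ\Gamma_1^{-1}$, so the components of $\Gamma_R$ are restrictions of elements of $\A$. It also applies to the maps
\[
(z,w)\mapsto(x+t^\kappa z,\ c+tw),\qquad x,c\in\R,\ t>0.
\]
Note that $U$ contains the analytic discs $\HH\times\{u\}$, $u\in\R$.

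\begin{lemma}\label{lemma:psi}
For each $R\ge1$ there is $\psi_R\in\A$ with $\|\psi_R\|_\infty\le1$ such that:
\begin{enumerate}
\item $\psi_R(i,R)\ne0$, and $|\psi_R(i,R)|\to1$ as $R\to\infty$;
\item on $\HH\times\R$ we have $|\psi_R(z,u)|\le2|u|/R$, and $\psi_R(z,u)\to0$ as $|z|+|u|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the ball, let $\psi_R$ be the second component of the extension of $\Gamma_R\circ\Gamma_1^{-1}$. On $\HH\times\R$,
\[
|\psi_R(z,u)|=\frac{2R|u|}{|z+i(u^2+R^2)|}\le\frac{2R|u|}{\max\{|z|,u^2+R^2\}},
\]
and $\psi_R(i,R)=2R^2/(1+2R^2)$. Both claims follow.

In the polydisc, write $\zeta_\pm=z\pm w$ and take the function of the first two variables
\begin{align*}
\psi_R&:=\frac{b_R(\zeta_+)-b_R(\zeta_-)}2\cdot\frac{1-b_{R^2}(\zeta_+)}2\cdot\frac{1-b_{R^2}(\zeta_-)}2\\
&\phantom{:}=\frac{2iRw}{(\zeta_++iR)(\zeta_-+iR)}\cdot\frac{iR^2}{\zeta_++iR^2}\cdot\frac{iR^2}{\zeta_-+iR^2}.
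\end{align*}
The first line shows that $\psi_R\in\A$ and that each factor is bounded by $1$. The second line gives (2), and also
\[
|\psi_R(i,R)|=\frac{2R^2}{R^2+(1+R)^2}\cdot\frac{R^4}{R^2+(1+R^2)^2}.\qedhere
\]
\end{proof}

Fix $R\ge1$ and an integer $L\ge4(R+1)$, and let $t_k:=L^{-2k}$ for $k\ge0$. Consider the Cantor set and its truncations
\[
K:=\Big\{\frac1L\sum_{j=0}^\infty\sigma_jt_j:\ \sigma_j\in\{0,1\}\Big\}\subset\Big[0,\frac2L\Big],\qquad
C_k:=\Big\{\frac1L\sum_{j=0}^{k-1}\sigma_jt_j:\ \sigma_j\in\{0,1\}\Big\}.
\]
If $k'\ge k$, the \emph{ancestor} in $C_k$ of $c'\in C_{k'}$ is the number $c''$ obtained by keeping the first $k$ digits. It satisfies $0\le c'-c''\le2t_k/L$. Given $c\in C_k$ and $1\le j\le k$, exactly $2^{j-1}$ elements $c''\in C_k$ first differ from $c$ at the digit $\sigma_{k-j}$, and for them
\begin{equation}\label{eqn:gap}
|c-c''|\ge\frac{t_{k-j}}{2L}=\frac12L^{2j-1}t_k .
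\end{equation}

For $k\ge0$, $c\in C_k$ and integers $0\le m<t_k^{-\kappa}$, define
\[
g_{k,c,m}(z,w):=\big(t_k^\kappa(mL+z),\ c+t_kw\big),\qquad P_{k,c,m}:=g_{k,c,m}(i,R).
\]
We write $g_P=g_{k,c,m}$ if $P=P_{k,c,m}$. Let $S_k$ be the finite set of these points with a given $k$, and let
\[
S=S(R,L):=\bigcup_{k\ge0}S_k\subset\HH\times\R .
\]

\begin{proposition}\label{prop:almost}
For $P\in S$, the function $\psi_P:=\psi_R\circ g_P^{-1}$ has the same norm in $\A$ as $\psi_R$, and $\psi_P(P)=\psi_R(i,R)$. Moreover, $|\psi_P|\le\eta(R,L)$ on $S\setminus\{P\}$, where $\eta(R,L)\to0$ as $L\to\infty$ for each fixed $R$.
\end{proposition}

\begin{proof}
Only the last claim needs proof. Let $P=P_{k,c,m}$ and $P'=P_{k',c',m'}$ be distinct, and write $g_P^{-1}(P')=(z,u)\in\HH\times\R$. Then
\[
\im z=(t_{k'}/t_k)^\kappa,\qquad u=(c'-c+Rt_{k'})/t_k.
\]
There are four cases.
\begin{itemize}
\item If $k'<k$, then $|z|\ge L^2$.
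\item If $k'=k$ and $c'=c$, then $m'\ne m$ and $|z|\ge L$.
\item If $k'\ge k$ and the ancestor of $c'$ in $C_k$ is not $c$, then \eqref{eqn:gap} gives $|u|\ge L/2-(R+1)\ge L/4$.
\item If $k'>k$ and the ancestor of $c'$ in $C_k$ is $c$, then $0\le u\le2/L+R/L^2\le3/L$.
\end{itemize}
So either $|z|+|u|\ge L/4$ or $|u|\le3/L$, and the claim follows from Lemma \ref{lemma:psi}(2).
\end{proof}

\begin{proposition}\label{prop:noninterp}
For all $R$ and $L$ as above, the finite subsets of $S(R,L)$ have unbounded interpolation constants for $H^\infty(U)$, and hence also for $\A$.
\end{proposition}

\begin{proof}
Suppose that all these constants are smaller than some $M>1$. Let $\tau$ be the probability measure on $K$ for which the digits $\sigma_j$ are independent and uniform. Its support is $K$, and for every $k$ and every continuous $\phi$,
\begin{equation}\label{eqn:self}
\int_K\phi\,d\tau=2^{-k}\sum_{c\in C_k}\int_K\phi(c+t_ku)\,d\tau(u).
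\end{equation}
Define
\[
\theta:=\inf\Big\{\int_K\int_0^L|f(x+i,u)|^2\,dx\,d\tau(u):\ f\in H^\infty(U),\ \|f\|_\infty\le M,\ f(i,R)=1\Big\}.
\]
We claim that $\theta>0$. By Montel's theorem the infimum is attained at some $f$. If $\theta=0$, then $f(i,u)=0$ for all $u\in K$. But $f(i,\cdot)$ is holomorphic in a strip containing $\R$, and $K$ is infinite and compact. This forces $f(i,R)=0$, a contradiction.

Fix $N\geq1$. Apply Lemma \ref{lemma:avg} to $S_0\cup\dots\cup S_N$ and put $v_k:=\sum_{P\in S_k}|f_P|^2$, so that
\begin{equation}\label{eqn:sum}
v_0+\dots+v_N\le M^2\quad\text{on }U.
\end{equation}
Each $f_P\circ g_P$ is admissible in the definition of $\theta$. The intervals $t_k^\kappa[mL,(m+1)L]$, $0\le m<t_k^{-\kappa}$, tile $[0,L]$, and $S_k$ has $2^kt_k^{-\kappa}$ points. Hence \eqref{eqn:self} gives
\begin{equation}\label{eqn:lower}
\int_K\int_0^Lv_k(x+it_k^\kappa,u)\,dx\,d\tau(u)
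=2^{-k}t_k^\kappa\sum_{P\in S_k}\int_K\int_0^Lv_k\big(g_P(x+i,u)\big)\,dx\,d\tau(u)\ge\theta .
\end{equation}

It remains to bring these estimates to a common height. Let $p_s(x)=s/(\pi(x^2+s^2))$ be the Poisson kernel of $\HH$, and let $y=t_N^\kappa$. For $u\in K$, the function $v_k(\cdot,u)$ is bounded, continuous and subharmonic in $\HH$. So on $\{\im z>y\}$ it is majorized by the Poisson integral of its values on $\{\im z=y\}$. By the semigroup property of $p_s$, for $0\le k\le N$,
\begin{align*}
\int_\R v_k(x+iy,u)\,p_{2-y}(x)\,dx&\ge\int_\R v_k(x+it_k^\kappa,u)\,p_{2-t_k^\kappa}(x)\,dx\\
&\ge\frac1{\pi(L^2+4)}\int_0^Lv_k(x+it_k^\kappa,u)\,dx .
\end{align*}
Integrate against $\tau$ and sum over $k$. By \eqref{eqn:sum} and \eqref{eqn:lower},
\[
M^2\ge\frac{(N+1)\,\theta}{\pi(L^2+4)}.
\]
Since $\theta$ does not depend on $N$, this is impossible for large $N$.
\end{proof}

We can now give the finite version of the counterexample.

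\begin{theorem}\label{theo:finite}
There are finite sets $F_l\subset S(R_l,L_l)$, with $L_l\to\infty$, whose constants for $\A$ satisfy
\[
M(F_l)\to\infty\qquad\text{and}\qquad\inf_l\delta(F_l)>0 .
\]
If $\A=H^\infty(\Omega)$, they can be chosen so that $\delta(F_l)\to1$.
\end{theorem}

\begin{proof}
Take $R_l=1$ and large integers $L_l\to\infty$. By Propositions \ref{prop:almost} and \ref{prop:noninterp}, Lemma \ref{lemma:min} applies to the functions $\psi_P/\|\psi_1\|_\A$, with a fixed $a>0$ and with $\eta\to0$. If $\A=H^\infty(\Omega)$, take instead $R_l\to\infty$, and then $L_l$ so large that $\eta(R_l,L_l)\to0$. Apply Lemma \ref{lemma:min} to the functions $\psi_P$ themselves; now $a\to1$ by Lemma \ref{lemma:psi}(1).
\end{proof}

\section{The Carleson measures generated by the configurations}\label{sec:cm}

Let $\rkhs=A^2_\beta(\B_n)$ with $\beta>1$ in the case of the ball. In the case of the polydisc, let $\rkhs=H^2(\D^n)$ and put $\beta=2$. For a set $Z\subset\Omega$, denote by $G(Z)$ the Gram matrix of the normalized kernels of $\rkhs$ at its points. Then $Z$ is Carleson for $\rkhs$ if and only if $G(Z)$ is bounded on $\ell^2$, and it is interpolating for $\rkhs$ if and only if $G(Z)$ is bounded and invertible. Applying an automorphism to $Z$ only conjugates $G(Z)$ by a diagonal unitary matrix.

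\begin{proposition}\label{prop:gram}
As $L\to\infty$, $\|G(S(R,L))-I\|\to0$, uniformly in $1\le R\le L/4-1$.
\end{proposition}

\begin{proof}
The implicit constants below depend only on $\beta$. Let $P=(x+ih,u)\in S_k$ and $P'=(x'+ih',u')\in S_{k+l}$, with $l\ge0$. Set
\[
\lambda:=\frac{h'}h=L^{-2\kappa l},\qquad X:=\frac{x-x'}{t_k^\kappa},\qquad Y:=\frac{u-u'}{t_k}.
\]
A computation with $\Gamma_1$ shows that $|G_{PP'}|$ equals
\[
\left(\frac{2\sqrt\lambda}{|1+\lambda+Y^2-iX|}\right)^\beta
\qquad\text{or}\qquad
\frac{4\lambda}{|1+\lambda-i(X+Y)|\,|1+\lambda-i(X-Y)|}
\]
in the ball and in the polydisc, respectively. In the second formula, the numbers $|X\pm Y|$ are $|X|+|Y|$ and $\big||X|-|Y|\big|$ in some order. Therefore, in both cases,
\begin{equation}\label{eqn:entry}
|G_{PP'}|\lesssim\lambda^{\beta/2}\,(1+|Y|)^{-r}\,\Big(1+\big||X|-(2-\kappa)|Y|\big|\Big)^{-s},
\end{equation}
where $r=\beta-1$, $s=(1+\beta)/2$ in the ball, and $r=1/2$, $s=3/2$ in the polydisc. Since $s>1$, the last factor in \eqref{eqn:entry} has sum $\lesssim1+1/d$ when $X$ runs through an arithmetic progression of step $d$ and $Y$ is fixed.

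Write $P=P_{k,c,m}$ and $P'=P_{k+l,c',m'}$, and let $c''$ be the ancestor of $c'$ in $C_k$. If $c''\ne c$, then \eqref{eqn:gap} and $L\ge4(R+1)$ give
\[
|Y|\ge\frac{|c-c''|}{t_k}-(R+1)\ge\frac{|c-c''|}{2t_k}.
\]
Again by \eqref{eqn:gap}, for every $c\in C_k$,
\[
\sum_{c''\in C_k\setminus\{c\}}\Big(\frac{|c-c''|}{t_k}\Big)^{-r}\lesssim\Sigma:=\sum_{j\ge1}2^jL^{-r(2j-1)},
\]
and $\Sigma\to0$ as $L\to\infty$. We may assume that $\Sigma\le1$.

Let $l=0$. Separating the terms with $c'=c$, for which $Y=0$ and $X$ is a nonzero multiple of $L$, we get
\[
\sum_{P'\in S_k\setminus\{P\}}|G_{PP'}|\lesssim L^{-s}+\Sigma .
\]
Now let $l\ge1$. As $m'$ varies, $X$ moves with step $\lambda L$; as $m$ varies, it moves with step $L$. Each element of $C_k$ is the ancestor of $2^l$ elements of $C_{k+l}$. Hence
\[
\sum_{P'\in S_{k+l}}|G_{PP'}|\lesssim2^l\lambda^{\beta/2-1},\qquad\sum_{P\in S_k}|G_{PP'}|\lesssim\lambda^{\beta/2}.
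\]
By Schur's test, the part of $G$ formed by the blocks $S_k\times S_{k+l}$, $k\ge0$, has norm $\lesssim2^{l/2}\lambda^{(\beta-1)/2}$. Since $G$ is Hermitian,
\[
\|G-I\|\lesssim L^{-s}+\Sigma+\sum_{l\ge1}2^{l/2}L^{-\kappa l(\beta-1)},
\]
which tends to $0$ as $L\to\infty$.
\end{proof}

\section{From finite sets to sequences}\label{sec:seq}

We write $Q_1$ for the first coordinate of a point $Q\in\C^n$.

\begin{proof}[Proof of Theorem \ref{theo:inv}]
Let $(\varphi_s)_{s\in\R}$ be the one-parameter group of automorphisms of $\Omega$ whose first component is
\[
\frac{z_1\cosh s+\sinh s}{z_1\sinh s+\cosh s}.
\]
The other coordinates are divided by $z_1\sinh s+\cosh s$ in the ball, and are left unchanged in the polydisc. Let $h(z):=(1-z_1^2)/2$, so that $h\in\A$ and $\|h\|_\infty=1$. For each $z\in\Omega$,
\begin{equation}\label{eqn:h}
\lim_{s\to\pm\infty}h(\varphi_s(z))=0,\qquad\lim_{s\to+\infty}h(i\varphi_s(z))=1 .
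\end{equation}

Take the sets $F_l$, $l\ge1$, from Theorem \ref{theo:finite}. Moving $F_l$ by an automorphism $i\varphi_s$, we may assume that $|h|\ge l/(l+1)$ on $F_l$. For $P\in F_l$, choose $f_P$ in the unit ball of $\A$ which vanishes on $F_l\setminus\{P\}$ and has $|f_P(P)|\ge\frac l{l+1}\delta(F_l)$. Then $\phi_P:=hf_P/(hf_P)(P)$ equals $1$ at $P$, vanishes on the rest of $F_l$, and
\[
\|\phi_P\|_\A\le N_l:=\Big(1+\frac1l\Big)^2\frac{\|h\|_\A}{\delta(F_l)}.
\]
Note that $N:=\sup_lN_l<\infty$, and that $N_l\to1$ if $\A=H^\infty(\Omega)$.

Given real numbers $s_l$, put $Z_l:=\varphi_{s_l}(F_l)$. For $Q=\varphi_{s_l}(P)\in Z_l$, put $\Phi_Q:=\phi_P\circ\varphi_{-s_l}$. By \eqref{eqn:h}, if $Q'=\varphi_{s_m}(P')\in Z_m$, then $\Phi_Q(Q')=\phi_P(\varphi_{s_m-s_l}(P'))$ tends to $0$ as $|s_m-s_l|\to\infty$. Likewise, $\rho(Q_1,Q_1')\to1$. We can therefore choose $s_1<s_2<\dots$ inductively so that
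\begin{equation}\label{eqn:far}
\sum_{Q\in Z_l,\ Q'\in Z_m}\Big(|\Phi_Q(Q')|+\big(1-\rho(Q_1,Q_1')^2\big)^{1/2}\Big)\le2^{-l-m},\qquad l\ne m.
\end{equation}
In particular the sets $Z_l$ are disjoint. Let $Z$ be their union. Claim (2) holds because $M(Z_l)=M(F_l)\to\infty$.

To prove (1), write the matrix $(\Phi_Q(Q'))_{Q,Q'\in Z}$ as $I+E$. By \eqref{eqn:far}, the row of $E$ indexed by $Q\in Z_l$ has $\ell^1$ norm at most $2^{-l}\le1/2$. Hence $W:=\sum_{j\ge0}(-E)^j$ inverts $I+E$, and the same row of $W-I$ has $\ell^1$ norm at most $2^{1-l}$. The series $\sum_{Q'}W_{QQ'}\Phi_{Q'}$ converges in $\A$. Its sum equals $1$ at $Q$, vanishes on $Z\setminus\{Q\}$, and has norm at most $N_l+2^{1-l}N$. Thus
\[
\delta(Q,Z)\ge\frac1{N_l+2^{1-l}N},\qquad Q\in Z_l,
\]
which gives (1).

For (3), let $\rkhs$ be any of the spaces of Section \ref{sec:cm}. By Proposition \ref{prop:gram}, the finite diagonal blocks $G(Z_l)-I$ tend to $0$ in norm. We also have
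\[
|G_{QQ'}|\le\big(1-\rho(Q_1,Q_1')^2\big)^{1/2}.
\]
This is clear in the polydisc, and in the ball it follows from $\beta>1$ and the Schwarz--Pick lemma. So, by \eqref{eqn:far}, the entries outside the diagonal blocks are summable. Therefore $G(Z)-I$ is compact, and it suffices to show that $G(Z)$ is injective.

An element of the kernel of $G(Z)$ gives a relation $\sum_Qa_Qk_Q/\|k_Q\|=0$ with $a\in\ell^2$. Fix $Q\in Z_l$. By \eqref{eqn:far}, the first coordinates of the points of $Z\setminus Z_l$ are the zeros of a Blaschke product $B$ with $B(Q_1)\neq0$. The function $B(z_1)$ belongs to $\rkhs$, because the powers $z_1^j$ are orthogonal and have norm at most $1$. Polynomials are multipliers of $\rkhs$, so multiplying $B(z_1)$ by a suitable one we obtain an element of $\rkhs$ that vanishes on $Z\setminus\{Q\}$ but not at $Q$. Pairing it with the relation gives $a_Q=0$.
\end{proof}

To pass to smooth domains we use a theorem of Kim and Zhang \cite{KZ} on the squeezing function, in the following form.

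\begin{theorem}[Kim--Zhang \cite{KZ}]\label{theo:KZ}
Let $\Omega\subset\B_n$ be a domain, let $p\in\partial\Omega\cap\partial\B_n$, and suppose that $\partial\Omega$ is $C^2$ near $p$. For every sequence $a_j\to p$ in $\Omega$ there are numbers $r_j\to1$ and injective holomorphic maps $\Theta_j\colon\Omega\to\B_n$ with $\Theta_j(a_j)=0$ and $\Theta_j(\Omega)\supset r_j\B_n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Corollary \ref{coro:union}, it is enough to find a strongly separated sequence with $\delta(z_j,Z)\to1$ whose finite subsets have unbounded interpolation constants. For the ball and the polydisc, Theorem \ref{theo:inv} does this.

Let $\Omega$ be bounded with $C^2$ boundary. Considering a point of $\overline\Omega$ farthest from the origin, we may assume after a dilation and a unitary map that $\Omega\subset\B_n$ and $p=(1,0,\dots,0)\in\partial\Omega$. Take $\Theta_j$ as in Theorem \ref{theo:KZ}. Given a finite set $F\subset\B_n$, the set $F^{(j)}:=\Theta_j^{-1}(F)$ has the same cardinality for large $j$. Computing the constants of $F$ in $H^\infty(\B_n)$ and those of $F^{(j)}$ in $H^\infty(\Omega)$, we have
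\[
\delta(F^{(j)})\ge\delta(F),\qquad\liminf_{j\to\infty}M(F^{(j)})\ge M(F).
\]
The first inequality follows by composing with $\Theta_j$. The second follows by composing interpolating functions with $\Theta_j^{-1}$ on $r_j\B_n$ and applying Montel's theorem. Moreover, the first component of $\Theta_j^{-1}$ takes values in $\D$ and tends to $1$ at the origin, so it tends to $1$ locally uniformly. Hence the first coordinates of all points of $F^{(j)}$ tend to $1$.

Let $F_l$ be the sets of Theorem \ref{theo:finite} for $H^\infty(\B_n)$. We can choose $Z_l=F_l^{(j_l)}$ inductively so that $M(Z_l)\ge M(F_l)/2$ and
\[
\prod_{Q'\in Z_m}\rho(Q_1,Q_1')\ge\exp(-2^{-l-m}),\qquad Q\in Z_l,\ m\ne l.
\]
Let $Z=\bigcup_lZ_l$, and let $B_l$ be the Blaschke product whose zeros are the first coordinates of the points of $Z\setminus Z_l$. Multiplication by $B_l(z_1)$ shows that $\delta(Q,Z)\ge\exp(-2^{-l})\,\delta(F_l)$ for $Q\in Z_l$. These bounds are positive and tend to $1$, while $M(Z_l)\to\infty$.
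\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:scale}]
The coordinate functions are multipliers of $A^2_\alpha(\B_n)$. If $\varphi$ is an automorphism and $a=\varphi^{-1}(0)$, then $f\mapsto(k_a/\|k_a\|)\,f\circ\varphi$ is unitary on $A^2_\alpha(\B_n)$, and it conjugates multiplication by $g$ into multiplication by $g\circ\varphi$. So $\A$ is conformally invariant. For $n\ge2$, Theorem \ref{theo:inv} shows that the implication in (1) fails for every $\alpha>0$, and that the one in (2) fails for every $\alpha>1$.

The other cases are the known results recalled in the introduction. If $n=1$ and $\alpha\ge1$, then $\A=H^\infty(\D)$ and both implications hold by \cite{Car}. If $\alpha\le1$, the implication in (2) holds by \cite{AHMR}, since strong separation implies weak separation. If $n=1$ and $\alpha<1$, the implication in (1) fails by \cite{CDH}.
\end{proof}

\begin{remark}
The sets $S(R,L)$ are explicit, but their subsets $F_l$ are selected by minimality. Our results rule out Carleson's criterion, alone or together with the Carleson measure condition. They do not supply a geometric description of the interpolating sequences for $H^\infty(\B_n)$ or $H^\infty(\D^n)$.
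\end{remark}

\end{document}
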